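\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\fr}{\mathfrak}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}

\title[Finite Multiplicities for Algebraic Subgroups]{Finite Multiplicities in Discrete Series Branching Laws for Algebraic Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
If $G$ is a connected, linear, semisimple Lie group, $H$ is an algebraic subgroup, and $\pi$ is a discrete series representation of $G$ with coadjoint orbit $\cO$, we prove that the direct integral decomposition of $\pi|_H$ has finite multiplicities if and only if almost every symplectic reduction of $\cO$ by $H$ is compact. The subgroup need not be reductive, and the spectrum need not be discrete. We also prove that, for any unipotent subgroup $U$, the representation $\pi$ occurs in $L^2(U\backslash G,e^{i\psi})$ exactly when $\psi$ is the restriction of a point of $\cO$. The first result is deduced from the second by studying the limits of conjugates of subgroups at infinity.
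\end{abstract}

\maketitle

\section{Introduction}

If $\pi$ is an irreducible unitary representation of a Lie group $G$ and $H$ is a closed subgroup of type I, then $\pi|_H$ is described by a measure class on $\widehat H$ and a multiplicity function. One says that $\pi|_H$ has \emph{finite multiplicities} if this function is finite almost everywhere. Equivalently, the commutant of $\pi(H)$ is a finite von Neumann algebra. This paper determines when that happens for discrete series representations.

In \cite{HHO}, Harris, He, and \'Olafsson build on work of \O rsted and Vargas \cite{OV} to prove finite multiplicities for all discrete series when $(G,H)$ is a symmetric pair satisfying a transitivity hypothesis. They ask for a criterion that decides the question for an individual $\pi$. In \cite{KO}, Kobayashi and Oshima show that, for reductive $H$, all smooth multiplicities are finite exactly when $(G\times H)/\operatorname{diag}H$ is real spherical. Frahm \cite{Fr} shows that smooth multiplicities bound unitary ones, so real sphericity is a sufficient condition in our problem. For reductive $H$ and an individual $\pi$, two stronger properties have been characterized. One is boundedness of the multiplicities \cite{Ki1}. The other is admissibility, which means finite multiplicities together with a discrete spectrum (see \cite{DV}, \cite{Pa}, and the account of Kobayashi's theory in \cite{Ki2}).

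For nonreductive $H$, Aizenbud and Gourevitch \cite{AG} give sufficient conditions for the finiteness of certain smooth multiplicities. A conjecture of Duflo, stated in \cite{LOY}, relates admissibility to the moment map of a coadjoint orbit; see \cite{Li}, \cite{LOY} for nonreductive cases. Our criterion uses the same moment map, and it allows a continuous spectrum.

Throughout, $G$ is a connected, linear, semisimple Lie group with a compact Cartan subgroup $T$. The problem for a reductive algebraic group such as $U(n,1)$ reduces to this case, since the center acts by scalars and passing to a subgroup of finite index does not affect finiteness of multiplicities. By an \emph{algebraic subgroup} we mean an open subgroup of the real points of an algebraic subgroup defined over $\RR$. Such groups are of type I. We divide weights of $T$ by $i$ and regard them as elements of $\fr t^*\subset\fr g^*$. The discrete series $\pi=\pi_\lambda$ with Harish-Chandra parameter $\lambda$ is then attached to the orbit $\cO=G\cdot\lambda$.

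\begin{theorem}\label{main}
Suppose $\pi$ is a discrete series representation of $G$ and $H\subset G$ is any algebraic subgroup. Let $p:\cO\to\fr h^*$ be the restriction map. The following are equivalent.
\begin{enumerate}
\item The restriction $\pi|_H$ has finite multiplicities.
\item For almost every $\eta\in\cO$, the reduced space $p^{-1}(H\cdot p(\eta))/H$ is compact.
\end{enumerate}
These conditions depend only on the Weyl chamber containing $\lambda$. If $H$ is reductive, they hold if and only if the preimage under $p$ of every compact set has relatively compact image in $H\backslash\cO$.
\end{theorem}

For symmetric $H$, this replaces the hypothesis in Theorem 1.1 of \cite{HHO} by a necessary and sufficient condition, and it gives a geometric answer to the question raised there. The main ingredient in the proof is the following result.

\begin{theorem}\label{unip}
Suppose $\pi$ is a discrete series representation of $G$, $U\subset G$ is a connected unipotent subgroup, and $\psi\in\fr u^*$ vanishes on $[\fr u,\fr u]$. Then $\pi$ is a subrepresentation of $L^2(U\backslash G,e^{i\psi})$ if and only if $\psi=\eta|_{\fr u}$ for some $\eta\in\cO$.
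\end{theorem}

When $(U,\psi)$ is a Whittaker datum of a quasisplit group, this is the square integrable form of the Kostant section criterion of Adams and Kaletha \cite[Proposition 3.3.3]{AK}. We prove Theorem \ref{unip} by translating to a large parameter and then using semiclassical analysis, in the spirit of \cite{NV} and \cite[Section 12]{DKKS}. Two other borrowed ideas enter the proof of Theorem \ref{main}. One is the inductive method of Mackey and Duflo \cite{Ma}, \cite{Du}. The other is the principle that compactness of an operator is detected by its limits at infinity \cite{RRS}.

Two cases remain outside our results. The first is that of nonlinear groups, which are allowed in \cite{HHO}. Our translation argument uses the full rate of decay that integrality of $\lambda$ provides. The second is that of closed subgroups which are not algebraic. The example of lattices suggests that compactness should then be replaced by finiteness of volume, but we do not prove this.

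\section{A Framework for Unipotent Integrals}

After passing to a finite cover, we assume that $G$ is the group of real points of a simply connected algebraic group, realized as a group of matrices. Every regular weight is then a Harish-Chandra parameter. Fix an Iwasawa decomposition $G=KAN$ with $T\subset K$. Write the half sum of the positive restricted roots as $\rho=\sum_j\rho_j$ according to the simple factors of $G$, and let $h_j$ be the Coxeter number of the complexified $j$th factor. For $g=k_1\exp(X)k_2$ with $X$ in the closed positive chamber, put
\[
r(g)=e^{\rho(X)},\qquad s(g)=\exp\sum_j\frac{\rho_j(X)}{h_j-1}.
\]
Then $1\le r^\kappa\le s\le r$ for some $\kappa>0$. A power $s^m$ is the operator norm in a tensor product of the representations $\bigwedge^{\dim\fr n_j}\fr g_j$. On $\exp(X)$, this norm is attained at a unit vector $v_+$ whose line has the minimal parabolic subgroup as its stabilizer. The same applies to $r$. Thus $r$ and $s$ are semialgebraic and submultiplicative. They are also invariant under inversion.

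Let $\Xi$ be Harish-Chandra's spherical function. For $\epsilon>0$, a standard parabolic subgroup $Q=M_QA_QN_Q$, and $x\in M_Q$, we have the estimates \cite{HC}
\begin{equation}\label{hc}
r^{-1}\le\Xi\le Cr^{-1+\epsilon},\quad \int_G r^{-2-\epsilon}<\infty,\quad
\int_{N_Q}r(xn)^{-1-\epsilon}dn\le C\,\Xi_{M_Q}(x).
\end{equation}
Suppose a positive function on a unipotent group changes by bounded factors under bounded translations. If it is integrable, then it is integrable over every connected subgroup, by Fubini's theorem. In particular, $\int_Ur^{-1-\epsilon}<\infty$ for every unipotent $U$. (Unipotent groups are always taken to be connected.)

We use two facts about a nonnegative, $K$ biinvariant function $a$ \cite{CHH}. Its norm as a convolution operator on $L^2(G)$ is $\int a\,\Xi$, and $\int a(xg)a(g)\,dg\le\|a\|_2^2\,\Xi(x)$.

By a theorem of Mili\v ci\'c \cite{Mi}, the $K$ finite matrix coefficients of $\pi_\lambda$ are $O(\Xi^{1+t}(1+\log r)^q)$ for some $q$, provided that
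\[
|\langle\lambda,\beta^\vee\rangle|\ge\frac t4\sum_{\alpha}|\langle\alpha,\beta^\vee\rangle|
\]
for all noncompact roots $\beta$. The sum is over all roots. One quarter of it is the height of a dominant coroot, which is at most $h_j-1$. Applying the theorem to each simple factor, we obtain
\begin{equation}\label{decay}
|\langle gv,w\rangle|\le C\Lambda_\epsilon(g),\qquad \Lambda_\epsilon=r^{-1+\epsilon}s^{-1}.
\end{equation}
This extends to all $v,w\in\pi^\infty$, because each smooth vector is obtained from a $K$ finite one by applying a rapidly decreasing function on $G$ \cite{BK}. By uniform boundedness, $C$ may be taken to be a product of continuous seminorms of $v$ and $w$.

Fix a $K$ finite unit vector $v_0\in\pi$, and put $e(g)=d_\pi\langle v_0,gv_0\rangle$, where $d_\pi$ is the formal degree. Put $\omega=r^{-1-\kappa/2}$. Then $e=o(\omega)$ at infinity and $\int\omega\,\Xi<\infty$, so $e\in C_r^*(G)$. In any tempered representation, $e$ acts as the projection onto the copies of $v_0$ in the $\pi$ isotypic subspace. In particular, a tempered representation that weakly contains $\pi$ contains it.

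A \emph{pair} $(\fr u,\psi)$ consists of the Lie algebra of a unipotent subgroup $U$ and a form $\psi\in\fr u^*$ vanishing on $[\fr u,\fr u]$. We write $\psi(u)$ for $\psi(\log u)$. Pairs are topologized by their graphs in $\fr g\oplus\RR$. Let $\cH(U,\psi)$ be the space of functions with $F(ug)=e^{i\psi(u)}F(g)$ and $|F|\in L^2(U\backslash G)$. The right action $R$ of $G$ on this space is tempered, since $U$ is amenable. The sublinear operator
\[
\cM F(x)=\int_G|F(xg)|\,\omega(g)\,dg
\]
is therefore bounded on $L^2(U\backslash G)$. Define two conjugation invariant sets of pairs,
\[
\cQ_\pi=\{(\fr u,\psi):\pi\subset\cH(U,\psi)\},\qquad
\cC_\pi=\{(\fr u,\psi):\psi\in\cO|_{\fr u}\}.
\]
Theorem \ref{unip} says that they are equal. The stabilizer of a point of $\cO$ is a compact torus, so $\cO\to\fr u^*$ is a submersion. It follows that $\cC_\pi$ is open.

For a function $h$ on $G$ and for $v,w\in\pi^\infty$, put
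\[
\cA_\psi h(g)=\int_Uh(ug)e^{-i\psi(u)}du,\qquad
\ell^\psi_w(v)=\int_U\langle uv,w\rangle e^{-i\psi(u)}du.
\]
If $h\in C_c^\infty(G)$, then $R(e)\cA_\psi h(x)=\ell_w^\psi(xv_0)$ with $w=d_\pi\pi(\bar h)v_0$. Hence $(\fr u,\psi)\in\cQ_\pi$ if and only if some $\ell^\psi_w$ is nonzero. We also record that, for $a\in C_c(G)$ or $a$ the unit of convolution,
\begin{equation}\label{state}
\langle R(a)\cA_\psi h,\cA_\psi h\rangle=\int_{\fr u}e^{i\psi(Y)}k_a(\exp(-Y))\,dY,
\end{equation}
where $k_a(y)=\int_G(R(a)h)(yg)\overline{h(g)}\,dg$.

\begin{lemma}\label{limit}
Let $f_n$ be smooth functions on $G$ such that $f_n(1)=1$, the numbers $\cM f_n(1)$ are bounded, and $R(e)f_n=f_n$. Then a subsequence converges in $C^\infty(G)$ to a function $f$. If $f(ug)=e^{i\psi(u)}f(g)$ for some pair $(\fr u,\psi)$, then this pair belongs to $\cQ_\pi$.
\end{lemma}

\begin{proof}
The formula $f_n(x)=\int f_n(g)e(x^{-1}g)\,dg$ and \eqref{decay} bound all derivatives of $f_n$ locally uniformly. This gives the subsequence. Since $e=o(\omega)$, we may pass to the limit to get $\int fe=1$, with absolute convergence. Integrating first over $U$, we see that $\ell_{v_0}^\psi(gv_0)\ne0$ for some $g$.
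\end{proof}

\begin{lemma}\label{cone}
The set $\cQ_\pi$ is open. It is stable under $(\fr u,\psi)\mapsto(\fr u,t\psi)$ for $t>0$.
\end{lemma}

\begin{proof}
For fixed $h$, the right side of \eqref{state} is continuous in the pair. It defines positive functionals on $C_r^*(G)$ with locally bounded norms. Their values at $e$ are therefore continuous as well, which proves openness.

It remains to show that $\{t>0:(\fr u,t\psi)\in\cQ_\pi\}$ is closed in $(0,\infty)$. Let $t_n\to t$, and take nonzero $F_n\in R(e)\cH(U,t_n\psi)$. Since $\cM$ is bounded, there is a point $x_n$ with $\cM F_n(x_n)<2\|\cM\|\,|F_n(x_n)|$. Apply Lemma \ref{limit} to $f_n(g)=F_n(x_ng)/F_n(x_n)$. Write $(\fr u_n,\psi_n)=x_n^{-1}\cdot(\fr u,\psi)$. Since $it_n\psi_n$ is the restriction of $df_n(1)$, a subsequence of the pairs $(\fr u_n,t\psi_n)$ converges. Its limit lies in $\cQ_\pi$. Openness and conjugation invariance now give $(\fr u,t\psi)\in\cQ_\pi$.
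\end{proof}

\section{A Translation Principle}

\begin{proposition}\label{trans}
The set $\cQ_{\pi_\lambda}$ depends only on the Weyl chamber containing $\lambda$.
\end{proposition}

We will tensor with finite dimensional representations whose norms are $O(s^2)$. This growth exactly cancels the extra decay of two matrix coefficients in \eqref{decay}. Two lemmas supply the small additional gain that we need.

Call a unipotent subgroup $U$ \emph{critical} if $\int_Ur^{-1+\epsilon}=\infty$ for every $\epsilon>0$. For the kernel of a generic character, convergence statements like the next one appear in \cite{SV} and \cite{BP}.

\begin{lemma}\label{crit}
A critical subgroup contains the unipotent radical of a proper parabolic subgroup.
\end{lemma}

\begin{proof}
We may assume that $U\subset N$ is critical and that no proper subgroup of $U$ is critical. Clearly $U\neq1$. For an algebraic representation $W$ of $U$, write $|u|=\|u^{-1}\|_W$. We first show that $U$ acts trivially on $W$ whenever there is $c>0$ with
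\begin{equation}\label{gain}
\int_Ur(u)^{-1-\epsilon}|u|^c\,du<\infty\quad\text{for all }\epsilon>0.
\end{equation}
Otherwise the kernel $U'$ of $W$ is proper, so $r^{-1+\epsilon_0}$ is integrable on $U'$ for some $0<\epsilon_0<1$. Using a polynomial section of $U\to U/U'$, we see that $r^{-1+\epsilon_0}|u|^{-b}$ is integrable on $U$ for large $b$. Apply H\"older's inequality to this function and the one in \eqref{gain}, with exponents chosen to cancel the powers of $|u|$. For small $\epsilon$, the result contradicts criticality.

Next, let $Q$ be a standard parabolic subgroup with $U\subset N_Q$. We claim that its identity component $Q^0$ normalizes $U$. By Chevalley's theorem, $U$ is the stabilizer of a vector $v$ in a representation of $G$. Let $W$ be the span of $Q^0v$, and let $D$ be a compact neighborhood of $1$ in $Q^0$. The maps $q\mapsto Sqv$, with $S\in\operatorname{End}W$, form a finite dimensional space of real analytic functions, and each of them determines $S$. The sublevel set estimate for such a space gives $c>0$ such that, for each $C_1$,
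\[
\operatorname{vol}\{q\in D:\|n^{-1}qv\|\le C_1\}\le C|n|^{-c}\qquad(n\in N_Q).
\]
The integral in \eqref{gain} is at most a constant times the integral of the same function over $\{n\in N_Q:\|n^{-1}v\|\le 2\|v\|\}$. Substitute $q^{-1}nq$ for $n$ and average over $q\in D$. The sublevel estimate bounds the result by $C\int_{N_Q}r^{-1-\epsilon}<\infty$. So $U$ fixes every $qv$, which proves the claim.

In particular, $\fr u$ is stable under the minimal parabolic subalgebra $\fr m+\fr a+\fr n$. Suppose $\fr u$ contains a nonzero $X\in\fr g_\alpha$ for a simple restricted root $\alpha$. Then it contains $[\fr m+\fr a,X]=\fr g_\alpha$ and the ideal of $\fr n$ generated by $\fr g_\alpha$. That ideal is the nilradical of a maximal parabolic subalgebra, and we are done.

Suppose instead that $\fr u\cap\fr g_\alpha=0$ for every simple $\alpha$. Fix $\alpha$, and let $Q$ be the standard parabolic subgroup whose Levi factor has $\alpha$ as its only simple root. Then $U\subset\exp(\fr g_{2\alpha})N_Q$. For $Y\in\fr g_{2\alpha}$ we have
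\[
\Xi_{M_Q}(\exp Y)\le C(1+\|Y\|)^{-\dim\fr g_{2\alpha}-\frac12\dim\fr g_\alpha+\epsilon}.
\]
By \eqref{hc}, the function $r(\exp(Y)n)^{-1-\epsilon}(1+\|Y\|)^{1/4}$ is integrable on $\exp(\fr g_{2\alpha})N_Q$, and hence on $U$. This is \eqref{gain} for a faithful representation of $\exp\fr g_{2\alpha}$. Therefore $U\subset N_Q$, and $Q^0$ normalizes $U$. As $\alpha$ varies these groups generate $G$. So $U$ is normal and hence trivial, a contradiction.
\end{proof}

Define
\[
\Theta=\{g\in G:\ s(n)>s(g)^{1/2}\text{ and }s(ng)\le s(g)\text{ for some }n\in N\}.
\]

\begin{lemma}\label{thin}
Suppose $U\subset N$ is not critical. Then $\cA_0(r^{-1-\epsilon})$ belongs to $L^2(U\backslash G)$ for every $\epsilon>0$, and so does $\cA_0(r^{-1+\delta_0}1_\Theta)$ for some $\delta_0>0$.
\end{lemma}

\begin{proof}
For $k\in K$, let $S(k)=\sup\{s(n):n\in N,\ \|nkv_+\|\le1\}$. When $k$ is in the open Bruhat cell, $kv_+$ has trivial stabilizer in $N$. Orbits of unipotent groups are closed, so $S(k)$ is then finite. Since $S$ is semialgebraic, it follows that $\operatorname{vol}\{S>t\}\le Ct^{-c}$ for some $c>0$.

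If $g=k_1\exp(X)k_2$, then $s(ng)^m\ge s(g)^m\|nk_1v_+\|$. Thus $g\in\Theta$ implies $S(k_1)>s(g)^{1/2}$. Integration in polar coordinates shows that $h_1=r^{-1+\gamma}1_\Theta$ lies in $L^2(G)$ for some $\gamma>0$.

Let $h=(r^{-1-\epsilon})^{1-\theta}h_1^\theta$ with $0<\theta<1$. By H\"older's inequality,
\[
\|\cA_0h\|^2=\int_U\int_Gh(ug)h(g)\,dg\,du\le C\int_U\Xi(u)^{1-\theta}du.
\]
This is finite for small $\theta$. Taking $\epsilon$ small compared with $\theta\gamma$ proves the second assertion. The first follows from the same computation with $h=r^{-1-\epsilon}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trans}]
Call an irreducible representation $E$ of a simple factor \emph{small} if its highest weight $\varpi$ is minuscule or is the dominant short root. We have $\sum_{\alpha>0}\langle\varpi,\alpha^\vee\rangle\alpha=h_j\varpi$. Each coefficient on the left is $0$ or $1$, except for the coefficient $2$ when $\alpha=\varpi$. Hence $(h_j-1)\varpi\le2\rho_j$ on the positive chamber, and
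\begin{equation}\label{small}
\|g^{\pm1}\|_E\le Cs(g)^2.
\end{equation}
The nonzero weights of $E$ are extremal. The sum of all small representations is faithful and self dual, so its tensor powers contain every irreducible finite dimensional representation. Following a chain of constituents and adding the half sum of the positive roots, we see that any two regular weights in a chamber are joined by a chain of such weights whose steps are extremal weights of small representations.

It therefore suffices to prove $\cQ_\pi\subset\cQ_{\pi'}$ when $\pi=\pi_\lambda$ and $\pi'=\pi_{\lambda'}$ differ by one step. By the Zuckerman translation principle \cite[Chapter VII]{KV} and Casselman--Wallach globalization \cite{BK}, there is an embedding $\iota:\pi'^\infty\to\pi^\infty\otimes E$ onto a direct summand. Its transpose preserves smooth vectors.

Suppose $(\fr u,\psi)\in\cQ_\pi\setminus\cQ_{\pi'}$, with $U\subset N$, and let $U_0=\ker\psi\subset U$. Matrix coefficients of $\pi$ are cusp forms \cite{HC}, and some $\ell^\psi_{w_0}$ is nonzero. So $U_0$ contains no unipotent radical of a proper parabolic subgroup. By Lemma \ref{crit}, it is not critical. In the rest of the proof, $\cA_0$ denotes integration over $U_0$.

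If $\psi=0$, let $\ell=\ell^0_{w_0}$. Otherwise choose $X_0\in\fr u$ with $\psi(X_0)=1$, and choose $\beta\in C_c^\infty(0,\infty)$ so that $\ell=\int\beta(t)\ell_{w_0}^{t\psi}dt$ is nonzero. In both cases
\[
\ell(v)=\int_{U_0}\langle uv,w\rangle\,du
\]
for some $w\in\pi^\infty$. In the second case, $w$ is the integral of $\exp(yX_0)w_0$ against a Schwartz function of $y$.

The map $(\ell\otimes1)\iota:\pi'^\infty\to E$ is $U_0$ equivariant. It is nonzero, because the components of $\iota(\pi'^\infty)$ span a dense subspace of $\pi^\infty$. Choose $f\in E^*$ whose restriction to the image is nonzero and $U_0$ invariant. Then $\ell'=(\ell\otimes f)\iota$ is a nonzero, continuous, $U_0$ invariant functional on $\pi'^\infty$. Fix a unit vector $v'\in\pi'^\infty$. We claim that
\begin{equation}\label{conv}
\int_G|\ell'(gv')|\,\Lambda_\epsilon(g)\,dg<\infty\quad\text{for some }\epsilon>0.
\end{equation}

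Let $y$ minimize $s$ on the coset $U_0y$. The number $\ell'(yv')$ is the integral over $u\in U_0$ of the pairing of $w\otimes f$ with
\[
(uy\otimes y)\,\iota(v')=(1\otimes u^{-1})\,\iota(uyv').
\]
Estimate the left side by \eqref{decay} for $\pi$, and the right side by \eqref{decay} for $\pi'$. Together with \eqref{small}, this gives
\[
|\ell'(yv')|\le C\int_{U_0}\min(s(y),s(u))^2\,\Lambda_\epsilon(uy)\,du.
\]
Put $g=uy$. The minimum is at most $s(y)\le s(g)$, and it is at most $s(g)^{1/2}$ unless $g\in\Theta$. For $0<\delta<1$ we deduce
\begin{align*}
|\ell'(yv')|&\le Cs(y)^{1-\delta}\cA_0\big(r^{-1+\epsilon+\delta}(s^{-1/2}+1_\Theta)\big)(y),\\
s(y)^{1-\delta}\cA_0\Lambda_\epsilon(y)&\le\cA_0(r^{-1+\epsilon}s^{-\delta})(y).
\end{align*}
Take $2\delta<\min(\delta_0,\kappa/2)$ and $\epsilon=\min(\kappa,1)\delta/2$. By Lemma \ref{thin}, both averages on the right lie in $L^2(U_0\backslash G)$. The Cauchy--Schwarz inequality proves \eqref{conv}.

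It follows that, for every $w'\in\pi'^\infty$,
\begin{equation}\label{schur}
\ell'(w')=d_{\pi'}\int_G\ell'(gv')\langle w',gv'\rangle\,dg.
\end{equation}
Indeed, for $\phi\in C_c^\infty(G)$, the functional $\ell'\circ\pi'(\phi)$ is bounded. Schur orthogonality and a change of variable give \eqref{schur} for $\pi'(\phi)w'$. Now let $\phi$ run through an approximate identity and use \eqref{conv} for dominated convergence.

If $\psi=0$, then $\int_{U_0}\langle uv,w'\rangle du=0$ for all smooth $v,w'$, and \eqref{schur} gives $\ell'=0$. Suppose $\psi\ne0$, and let $w'_0\in\pi'^\infty$. The function $y\mapsto\ell'(\exp(yX_0)w'_0)$ is a finite sum of polynomials times functions $y\mapsto\ell(\exp(yX_0)v_j)$. Its Fourier spectrum thus lies in $\operatorname{supp}\beta$. Choose a Schwartz function $\gamma$ such that $t\mapsto\int\gamma(y)e^{ity}dy$ has compact support in $(0,\infty)$ and equals $1$ near $\operatorname{supp}\beta$. Then
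\[
w'=\int\gamma(y)\exp(yX_0)w'_0\,dy
\]
satisfies $\ell'(w')=\ell'(w'_0)$. The integral $\int_{U_0}\langle uv,w'\rangle du$ is a superposition of the numbers $\ell^{t\psi}_{w'_0}(v)$ with $t>0$. They all vanish, by Lemma \ref{cone} for $\pi'$. Again \eqref{schur} gives $\ell'=0$. This contradiction completes the proof.
\end{proof}

\section{A Nonvanishing Theorem}

We now prove Theorem \ref{unip}. We use the inner product on $\fr g$ defined by the Killing form and the Cartan involution, and we take the compact roots positive on $\lambda$ as the positive roots of $K$. Recall from \cite[Theorem 9.20]{Kn} that $\pi_\lambda$ has a $K$ type of highest weight $\lambda+\rho_n-\rho_c$. Every other highest weight of a $K$ type is obtained from this one by adding roots that are positive on $\lambda$.

\begin{proof}[Proof that $\cQ_\pi\subset\cC_\pi$]
Let $(\fr u,\psi)\in\cQ_\pi$. By Lemma \ref{cone} and Proposition \ref{trans}, $\pi_{k\lambda}$ embeds in $\cH(U,k\psi)$ for every integer $k\ge1$. Let $F_k$ be the image of a unit highest weight vector of the lowest $K$ type. The Casimir operators of $G$ and $K$ both act on $F_k$ by $k^2|\lambda|^2+O(k)$. Hence $\sum\|R(Y_j)F_k\|^2=k^2|\lambda|^2+O(k)$ for an orthonormal basis $Y_j$ of $\fr g$. The directions in $\fr t$ already contribute this amount, so
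\[
\sum_j\|R(Y_j)F_k-ik\lambda(Y_j)F_k\|^2=O(k).
\]
There is therefore a point $x_k$ at which $F_k\neq0$ and the linear form
\[
Y\mapsto \frac{R(Y)F_k(x_k)}{ikF_k(x_k)}
\]
is within $O(k^{-1/2})$ of $\lambda$. On $\Ad(x_k^{-1})\fr u$, this form equals $x_k^{-1}\cdot\psi$. So a subsequence of the pairs $x_k^{-1}\cdot(\fr u,\psi)$ converges to a pair $(\fr u',\lambda|_{\fr u'})\in\cC_\pi$. Since $\cC_\pi$ is open and invariant, it contains $(\fr u,\psi)$.
\end{proof}

\begin{proof}[Proof that $\cC_\pi\subset\cQ_\pi$]
We may assume $\psi=\lambda|_{\fr u}$. On a left $U$ invariant neighborhood of $1$, choose a smooth real function $\varphi$ with $\varphi(ug)=\psi(u)+\varphi(g)$ and $d\varphi(1)=\lambda$. Consider the vectors $e^{ik\varphi}\beta\in\cH(U,k\psi)$, where $\beta\in C_c^\infty(U\backslash G)$ is supported near the base point. Let $k\to\infty$, and then shrink the support of $\beta$. A diagonal argument gives $k_j\to\infty$ and unit vectors $F_j\in\cH(U,k_j\psi)$ such that
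\[
\|(ik_j)^{-d}R(D)F_j-\sigma_D(\lambda)F_j\|\to0.
\]
Here $D$ runs through finite sets of generators of the centers of $\mathcal U(\fr g)$ and $\mathcal U(\fr k)$, $d$ is the degree of $D$, and $\sigma_D$ is its principal symbol.

Decompose $F_j$ under $G$ and then under $K$. We find an irreducible tempered $\pi_j$, weakly contained in $\cH(U,k_j\psi)$, whose infinitesimal character divided by $k_j$ tends to $\lambda$ modulo the Weyl group. Moreover, $\pi_j$ has a $K$ type whose highest weight $\mu_j$ satisfies $\mu_j/k_j\to\lambda$.

A tempered representation outside the discrete series is a constituent of one induced from a proper cuspidal parabolic subgroup. The associated Cartan subgroup has a real root, and the infinitesimal character is purely imaginary on its coroot. Since $\lambda$ takes nonzero real values on all coroots, $\pi_j$ is a discrete series for large $j$.

Let $\lambda_j$ be its $K$ dominant parameter. Then $\mu_j=\lambda_j+\gamma_j+O(1)$ with $(\lambda_j,\gamma_j)\ge0$. Both $|\lambda_j|/k_j$ and $|\mu_j|/k_j$ tend to $|\lambda|$, so $\gamma_j=o(k_j)$. Thus $\lambda_j/k_j\to\lambda$, and $\lambda_j$ eventually lies in the chamber of $\lambda$. By Proposition \ref{trans}, $(\fr u,k_j\psi)\in\cQ_{\pi_j}=\cQ_\pi$. Lemma \ref{cone} finishes the proof.
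\end{proof}

\section{A Criterion at Infinity}

For the induction in the next section, we need a twisted form of the branching problem. A \emph{triple} $(B,Z,\chi)$ consists of an algebraic subgroup $B$ containing no simple factor of $G$, a normal unipotent subgroup $Z\subset B$, and a $B$ invariant form $\chi\in\fr z^*$. The group $B$ acts unitarily on $\cH(Z,\chi)$ by
\[
L(b)F(x)=m(b)F(b^{-1}x),
\]
where $m$ is a positive character trivial on $Z$. Let $\fr b^*_\chi$ be the affine space of extensions of $\chi$ to $\fr b$, and let $p:\cO\to\fr b^*$ be restriction. Consider the following conditions.
\begin{itemize}
\item[(F)] The representation of $B$ on $R(e)\cH(Z,\chi)$ has finite multiplicities.
\item[(C)] For Lebesgue almost every $\xi\in\fr b_\chi^*$, the space $p^{-1}(B\xi)/B$ is compact (possibly empty).
\end{itemize}

Let $U_B$ be the unipotent radical of $B$. We call the triple \emph{terminal} if either $U_B=Z$, or $\fr u_B/\ker\chi$ is a Heisenberg algebra with center $\fr z/\ker\chi$. In this section the triple is terminal. All the conditions we consider are unchanged when $B$ is replaced by its identity component, so we also assume $B=J\ltimes U_B$ with $J$ connected and reductive.

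Put
\[
\tilde{\fr b}=(\fr b\oplus\RR\one)/\{Y-\chi(Y)\one:Y\in\fr z\},
\]
with $\one$ central, and write $X\mapsto\tilde X$ for the map $\fr b\to\tilde{\fr b}$. We identify $\fr b_\chi^*$ with $\{\xi\in\tilde{\fr b}^*:\xi(\one)=1\}$. There is a decomposition $\tilde{\fr b}=\fr j\oplus\fr v\oplus\RR\one$, where $\fr v$ is a symplectic $J$ module, possibly zero. The $U_B$ orbit of $\xi\in\fr b_\chi^*$ contains exactly one form vanishing on $\fr v$. Denote its restriction to $\fr j$ by $\xi^\flat$. The map $\xi\mapsto\xi^\flat$ is polynomial, and $(\xi+\zeta)^\flat=\xi^\flat+\zeta$ for $\zeta\in\fr j^*$.

Call $\xi$ \emph{regular} if $\xi^\flat$ is regular semisimple. In that case $B\xi$ is closed, and the stabilizer of $\xi$ in $\tilde{\fr b}$ is $U_B$ conjugate to the sum of $\RR\one$ and a Cartan subalgebra of $\fr j$.

For $x\in G$, define the subalgebra
\[
\fr l_x=\{(\tilde X,\Ad(x^{-1})X):X\in\fr b\}\subset\tilde{\fr b}\oplus\fr g.
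\]
Observe that $p(x\eta)=\xi$ if and only if $(\xi,-\eta)$ annihilates $\fr l_x$. A \emph{limit algebra} is a limit $\fr l=\lim\fr l_{x_n}$ in the Grassmannian, where $x_n\to\infty$ in $B\backslash G$, such that $(\one,0)\notin\fr l$. We may then write
\[
\fr l\cap(\RR\one\oplus\fr g)=\{(\psi(Y)\one,Y):Y\in\fr u\}.
\]
We call $(\fr u,\psi)$ a \emph{limit pair}. Let $\fr d$ be the projection of $\fr l$ to $\fr g$, and let $\fr l_0=\fr l\cap\tilde{\fr b}$.

\begin{lemma}\label{structure}
The space $\fr u$ is an ideal of $\fr d$, and $\psi([\fr d,\fr u])=0$. Both $\fr u$ and the image of $\fr l_0$ in $\fr j$ consist of nilpotent matrices. The algebra $\fr d$ contains no nonzero ideal of $\fr g$.
\end{lemma}

\begin{proof}
The first statement holds because $\one$ is central. The characteristic polynomial of $X\in\fr b$ depends only on its image in $\fr j$. By continuity, if $(\tilde X,Y)\in\fr l$, then $Y$ has the same characteristic polynomial as the image of $\tilde X$ in $\fr j$. This gives the second statement.

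Suppose $\fr g=\fr g_1\oplus\fr g_2$, with $\fr g_1$ a simple ideal contained in $\fr d$. Then $\fr b$ projects onto $\fr g_1$. Consequently $\fr b\cap\fr g_1$ is an ideal of $\fr g_1$, and it must be zero. So $\fr b$ embeds in $\fr g_2$. For $X\in\fr b$, every eigenvalue of $\ad X$ on $\fr g_1$ is thus an eigenvalue on $\fr g_2$. This property survives conjugation and limits. It forces every element of $\fr g_1$ to be nilpotent, which is absurd.
\end{proof}

\begin{lemma}\label{free}
Let $\fr d\subset\fr g$ be any subalgebra containing no nonzero ideal of $\fr g$. Suppose $(\fr u,\psi)\in\cC_\pi$, where $\fr u$ is an ideal of $\fr d$. Then there is $\eta\in\cO$ with $\eta|_{\fr u}=\psi$ and $\fr d\cap\fr g_\eta=0$.
\end{lemma}

\begin{proof}
Identify $\fr g^*$ with $\fr g$ by the Killing form. On the manifold $\{\eta\in\cO:\eta|_{\fr u}=\psi\}$, choose a point $\eta$ where $\dim(\fr d\cap\fr g_\eta)$ is least. These intersections form a vector bundle near $\eta$. The tangent vectors at $\eta$ are the $[W,\eta]$ with $W\in\fr w=[\eta,\fr u]^\perp$.

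Suppose $0\ne Y\in\fr d\cap\fr g_\eta$. Extend $Y$ to a local section of the bundle and differentiate the equation $[Y,\eta]=0$. This gives $[Y,\fr w]\subset\fr d+\fr g_\eta$. The semisimple operator $\ad Y$ preserves $\fr g$, $\fr d$, $\fr u$, and $\fr w$. Denote its images in these spaces by primes. Applying $\ad Y$ once more gives $\fr w'\subset\fr d'$. Since $\fr u$ is an ideal of nilpotent matrices, it is orthogonal to $\fr d$. Taking orthogonal complements inside $\fr g'$, we have
\[
[\eta,\fr u']^\perp=\fr w'\subset\fr d'\subset(\fr u')^\perp.
\]
Because $\ad\eta$ is invertible on $\fr g'$, both inclusions are equalities. Thus $\eta$ normalizes the unipotent subalgebra generated by $\fr u'$.

If $\fr u'\ne0$, the Borel--Tits theorem \cite{BT} puts $\eta$ in a proper real parabolic subalgebra. Being semisimple, $\eta$ then lies in a Levi factor and commutes with a nonzero hyperbolic element. This is impossible, since $G_\eta$ is compact. So $\fr u'=0$ and $\fr d\supset[Y,\fr g]$. But the subalgebra generated by $[Y,\fr g]$ is a nonzero ideal of $\fr g$, a contradiction.
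\end{proof}

\begin{theorem}\label{terminal}
For a terminal triple, {\rm(F)} and {\rm(C)} are equivalent to each of the following.
\begin{itemize}
\item[(P)] The preimage in $\cO$ of each compact subset of $\fr b_\chi^*$ has relatively compact image in $B\backslash\cO$.
\item[(L)] No limit pair belongs to $\cQ_\pi=\cC_\pi$.
\end{itemize}
\end{theorem}

We treat the geometric implications first.

\begin{proof}[Proof that {\rm(L)}$\Rightarrow${\rm(P)}$\Rightarrow${\rm(C)}]
If (P) fails, there is a sequence $x_n\to\infty$ in $B\backslash G$ such that $p(x_n\lambda)$ converges in $\fr b_\chi^*$ to some $\xi$, and $\fr l_{x_n}$ converges to some $\fr l$. Then $(\xi,-\lambda)$ annihilates $\fr l$. So $\fr l$ is a limit algebra with $\psi=\lambda|_{\fr u}$, and (L) fails. Condition (P) implies (C), because almost every $\xi$ is regular and hence has a closed orbit.
\end{proof}

\begin{proof}[Proof that {\rm(C)}$\Rightarrow${\rm(L)}]
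Suppose the limit pair of $\fr l=\lim\fr l_{x_n}$ belongs to $\cC_\pi$. Choose $\eta$ as in Lemma \ref{free}. Since $\eta|_{\fr u}=\psi$, there is $\xi\in\fr b_\chi^*$ such that $(\xi,-\eta)$ annihilates $\fr l$. The map $\cO\to\fr d^*$ is a submersion at $\eta$. We may therefore move $\xi$ slightly within $\fr b_\chi^*\cap\fr l_0^\perp$ and adjust $\eta$ so that these properties persist.

By Lemma \ref{structure}, some regular semisimple $\zeta\in\fr j^*$ annihilates the image of $\fr l_0$. For large $t$, the form $\xi+t\zeta$ is regular. Thus regular forms are Zariski open and dense in $\fr b_\chi^*\cap\fr l_0^\perp$, and we may assume that $\xi$ is regular.

If $(\tilde X,Y)\in\fr l$ stabilizes $(\xi,\eta)$, then $Y=0$. The image of $\tilde X$ in $\fr j$ is then both nilpotent and semisimple. So $\tilde X\in\RR\one$, and hence $\tilde X=0$. It follows that
\[
B\times G\to\fr l^*,\qquad(b,g)\mapsto(b\xi,-g\eta)|_{\fr l}
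\]
is a submersion at the identity, where its value is $0$. Apply the implicit function theorem with parameters. For all $\xi'\in\fr b_\chi^*$ near $\xi$ and all large $n$, we obtain $(b_n,g_n)$ in a fixed compact set such that $(b_n\xi',-g_n\eta)$ annihilates $\fr l_{x_n}$. The points $x_ng_n\eta$ lie in $p^{-1}(B\xi')$ and tend to infinity in $B\backslash\cO$. So the reduced space is noncompact for an open set of $\xi'$.
\end{proof}

For the two remaining implications, we decompose $\cH(Z,\chi)$. Let $W_\chi$ be the Schr\"odinger--Weil representation, and let $\tilde J$ be the connected cover of $J$, of degree at most two, on which it is defined. (If $\fr v=0$, then $W_\chi$ is a character.) By the Stone--von Neumann theorem and the Plancherel theorem for $\tilde J$,
\begin{equation}\label{planch}
\cH(Z,\chi)\cong\int^\oplus\bar\sigma\otimes\Ind_B^G\sigma\ d\mu(\sigma),\qquad\sigma=\tau(\delta,\nu)\otimes W_\chi.
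\end{equation}
Here $\tau(\delta,\nu)$ runs through the genuine representations of $\tilde J$ induced from a cuspidal parabolic subgroup, a discrete series $\delta$, and a unitary character $e^{i\nu}$. On each such family, $\mu$ is equivalent to Lebesgue measure in $\nu$. The projection $R(e)$ acts on the second factors by projections $e_\sigma$. Condition (F) says that almost every $e_\sigma$ has finite rank.

For compact $\Omega\subset B\backslash G$, multiplication by $1_\Omega$ also acts on the second factors. Each $\sigma$ maps $C_c(B)$ to compact operators, as $\tau$ and the Schr\"odinger representation do for their groups. Hence $1_\Omega\Ind_B^G\sigma(a)$ is compact for $a\in C_c(G)$, and $1_\Omega e_\sigma$ is compact by approximation.

Fix a basis $X_j$ of $\fr b$. Let $\Pi_t$ be the spectral projection of $\Delta=-\sum dL(X_j)^2$ on $[0,t]$. It acts on the first factors in \eqref{planch}.

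\begin{proof}[Proof that {\rm(L)}$\Rightarrow${\rm(F)}]
Write $XF(x)=\frac{d}{dy}|_{y=0}F(\exp(yX)x)$ and $|F|_1=|F|+\sum|X_jF|$. On $\cH(Z,\chi)$, the map $X\mapsto XF$ factors through $\tilde{\fr b}$, with $\one$ acting by $i$. We claim that for every $\epsilon>0$ there is a compact $\Omega$ such that
\begin{equation}\label{point}
|F(x)|\le\epsilon\,\cM|F|_1(x)\qquad(F\in R(e)\cH(Z,\chi),\ Bx\notin\Omega).
\end{equation}
If not, there are $x_n\to\infty$ in $B\backslash G$ and $F_n$ with $F_n(x_n)=1$ and $\cM|F_n|_1(x_n)$ bounded. Pass to a subsequence along which $\fr l_{x_n}\to\fr l$ and $f_n=F_n(x_n\,\cdot)$ converges to $f$, as in Lemma \ref{limit}. Given $(c\one,Y)\in\fr l$, approximate it by $(\tilde X_n,Y_n)\in\fr l_{x_n}$. Then
\[
\int_G|Y_nf_n-icf_n|\,\omega\le C\|\tilde X_n-c\one\|\ \cM|F_n|_1(x_n)\to0.
\]
Thus $Yf=icf$. Since $f(1)=1$, the algebra $\fr l$ does not contain $(\one,0)$. By Lemma \ref{limit}, its limit pair lies in $\cQ_\pi$. This contradicts (L).

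On the range of $\Pi_tR(e)$, the $L^2$ norm of $|F|_1$ is at most $C_t\|F\|$. With $\epsilon$ small, \eqref{point} gives $\|(1-1_\Omega)\Pi_tR(e)\|\le\frac12$. Therefore $\|e_\sigma-1_\Omega e_\sigma\|\le\frac12$ for almost every $\sigma$ on which $\Pi_t$ is nonzero. A projection within distance $\frac12$ of a compact operator has finite rank. Letting $t\to\infty$ proves (F).
\end{proof}

\begin{proof}[Proof that {\rm(F)}$\Rightarrow${\rm(L)}]
We first show that (F) implies
\begin{equation}\label{tail}
\inf_\Omega\|(1-1_\Omega)\Pi_tR(e)\|=0\quad\text{for every }t.
\end{equation}
The argument includes a twisted form of the constant multiplicity theorem of \cite{HHO}.

For fixed $\delta$, the representation $\Ind_B^G\sigma$ is induced from a subgroup $B'=Q\ltimes U_B$, with $Q$ parabolic in $J$. It depends on $\nu$ only through the character $e^{i\nu\circ\mathsf a}$, where $\mathsf a:B'\to\fr a_Q$ is the logarithm of the $A_Q$ component. In a suitable basis, the coordinates $\mathsf a_j$ are logarithms of absolute values of algebraic characters, so $|\mathsf a_j|\le C\log r$. The functions
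\[
\tilde{\mathsf a}_j(g)=\inf_{b\in B'}\big(\mathsf a_j(b)+C\log r(b^{-1}g)\big)
\]
are finite, and they satisfy
\[
\tilde{\mathsf a}_j(bg)=\mathsf a_j(b)+\tilde{\mathsf a}_j(g),\qquad
|\tilde{\mathsf a}_j(gx)-\tilde{\mathsf a}_j(g)|\le C\log r(x).
\]
Multiplication by $e^{i\nu\circ\tilde{\mathsf a}}$ identifies the induced spaces for different $\nu$ and commutes with $1_\Omega$. After this identification, each element of $C_c(G)$ acts norm continuously in $\nu$. All these representations are tempered, so $e_\sigma$ is norm continuous too. Its rank is thus constant in $\nu$, and it is finite by (F). Consequently $\|(1-1_\Omega)e_\sigma\|\to0$ as $\Omega$ grows, uniformly for bounded $\nu$.

For $X\in\fr j$, the operator $d\tau(X)\otimes1$ is given by an element of $\mathcal U(\fr b)$ of degree at most two, independent of $\tau$. If $\Pi_t$ is nonzero on $\bar\sigma$, the Laplacian of $\tau$ therefore has an eigenvalue below a bound depending only on $t$. This leaves finitely many $\delta$ and a bounded set of $\nu$. We have proved \eqref{tail}.

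Now suppose that the limit pair $(\fr u,\psi)$ of $\fr l=\lim\fr l_{x_n}$ lies in $\cQ_\pi$. Choose $h\in C_c^\infty(G)$ with $R(e)\cA_\psi h\ne0$. Let $\phi$ be a smooth function on $B$ with $\phi(zb)=e^{i\chi(z)}\phi(b)$, supported near $1$ modulo $Z$. Put
\[
F_n=\int_{B/Z}\phi(b)L(b)\cA_\chi\big(h(x_n^{-1}\,\cdot)\big)\,db,\qquad\Phi=\phi^**\phi,
\]
where the convolution is over $B/Z$. With $k_a$ as in \eqref{state}, unfolding gives
\[
\langle R(a)F_n,F_n\rangle=\int_B\Phi(b)m(b)k_a(x_n^{-1}b^{-1}x_n)\,db
\]
for a left Haar measure.

The exponential map provides coordinates $X\in\fr b$ on the support of $\Phi$, with $X$ small modulo $\fr z$. Its Jacobian depends only on $X$ modulo $\fr z$. The product of $\Phi m$ with the Jacobian is thus a function $\tilde\Phi(\tilde X)$ satisfying $\tilde\Phi(\tilde X+c\one)=e^{ic}\tilde\Phi(\tilde X)$. Use Euclidean measure on $\fr l_{x_n}$. For constants $c_n>0$ independent of $a$ and $\phi$, we obtain
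\begin{equation}\label{test}
c_n\langle R(a)F_n,F_n\rangle=\int_{\fr l_{x_n}}\tilde\Phi(\tilde X)k_a(\exp(-Y))\,d(\tilde X,Y).
\end{equation}
On the support of the integrand, $Y$ has small eigenvalues and bounded exponential, so $Y$ is bounded. Also $\tilde X$ is bounded modulo $\RR\one$. Since $(\one,0)\notin\fr l$, the supports are uniformly bounded for large $n$. Hence \eqref{test} converges to the same integral over $\fr l$, which we call $I_\phi(a)$.

Take $\phi$ to be a fixed equivariant function with value $1$ at the identity, multiplied by a nonnegative bump function on $B/Z$. Let $\fr l_1$ be a linear complement in $\fr l$ to the graph of $\psi$. It injects into $\fr b/\fr z$. As the bump shrinks, the support of $\tilde\Phi|_{\fr l_1}$ shrinks to $0$ and its argument tends to $0$. So $I_\phi(a)/\int_{\fr l_1}\tilde\Phi$ tends to the right side of \eqref{state}.

Consider the states of $C_r^*(G)$ defined by $F_n/\|F_n\|$. We have shown that, as $n\to\infty$ and then the bump shrinks, they converge on $C_c(G)$ to the state defined by $\cA_\psi h/\|\cA_\psi h\|$. States have norm one, so they also converge at $e$. We can thus fix $\phi$ and $c>0$ with $\|R(e)F_n\|\ge c\|F_n\|$ for large $n$. Applying \eqref{test} to the derivatives of $\phi$ gives $\langle\Delta F_n,F_n\rangle\le C\|F_n\|^2$. For a sufficiently large $t$, it follows that $\|\Pi_tR(e)F_n\|\ge\frac c2\|F_n\|$. But the supports of the $F_n$ leave every compact subset of $B\backslash G$. This contradicts \eqref{tail}.
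\end{proof}

\section{A Reduction to Terminal Triples}

\begin{proposition}\label{all}
Conditions {\rm(F)} and {\rm(C)} are equivalent for every triple. They depend only on the Weyl chamber containing $\lambda$.
\end{proposition}

\begin{proof}
We use induction on $\dim B/Z$. Suppose first that there is no $B$ stable ideal $\fr z_1$ with
\begin{equation}\label{ideal}
\fr z\subsetneq\fr z_1\subset\fr u_B,\qquad[\fr z_1,\fr z_1]\subset\ker\chi.
\end{equation}
Then every characteristic abelian ideal of $\fr n_B=\fr u_B/\ker\chi$ lies in $\fr z/\ker\chi$, which is therefore the center and has dimension at most one. The intersection of $[\fr n_B,\fr n_B]$ with the second center is such an ideal. Every nonzero ideal of a nilpotent algebra meets its center, so the image of $[\fr n_B,\fr n_B]$ modulo the center is zero. Hence the triple is terminal. Theorem \ref{terminal} and Proposition \ref{trans} settle this case.

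Otherwise choose $\fr z_1$ as in \eqref{ideal}. Let $\chi_1$ range over the affine space of extensions of $\chi$ to $\fr z_1$, and let $B_1$ be its stabilizer in $B$. The induction hypothesis applies to each triple $(B_1,Z_1,\chi_1)$. It suffices to show that each of (F) and (C) holds for $(B,Z,\chi)$ exactly when it holds for almost all of these triples.

The Fourier transform along $Z_1/Z$ gives a $G$ equivariant isomorphism
\[
\cH(Z,\chi)\cong\int^\oplus\cH(Z_1,\chi_1)\,d\chi_1,
\]
and $B$ permutes the fibers by left translation. Its orbits on the affine space are locally closed. By Mackey's theory \cite{Ma}, the commutant of $B$ on $R(e)\cH(Z,\chi)$ is the direct integral, over these orbits, of the commutants of $B_1$ on $R(e)\cH(Z_1,\chi_1)$. A direct integral of von Neumann algebras is finite exactly when almost every fiber is finite. This proves the assertion for (F).

Now let $\xi\in\fr b^*$ extend $\chi_1$. Put $\xi_1=\xi|_{\fr b_1}$, and let $p_1:\cO\to\fr b_1^*$ be restriction. By \eqref{ideal}, we have $\exp(Y)\xi=\xi-\xi\circ\ad Y$ for $Y\in\fr z_1$. Hence $Z_1\xi=\xi+\fr b_1^\perp$. Since $B_\xi\subset B_1$, there are homeomorphisms
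\[
p_1^{-1}(B_1\xi_1)/B_1=p^{-1}(B_1\xi)/B_1\cong p^{-1}(\xi)/B_\xi\cong p^{-1}(B\xi)/B.
\]
The set of $\xi$ for which this space is compact is semialgebraic, and in particular measurable. Fubini's theorem proves the assertion for (C).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $H$ contains a simple factor $G_1$ of $G$, then $G=G_1\times G_2$ and $H=G_1\times H_2$. Removing $G_1$ changes none of the conditions in the theorem. So we may assume that $(H,\{1\},0)$ is a triple.

The space $R(e)L^2(G)$ is the contragredient of $\pi$. Thus (F) is condition (1). By Lemma \ref{free} with $\fr u=0$ and $\fr d=\fr h$, the analytic map $p$ is a submersion at one point of $\cO$, and hence almost everywhere. Together with Sard's theorem, this shows that a subset of $p(\cO)$ is null if and only if its preimage is null. Thus (C) is condition (2). Proposition \ref{all} gives their equivalence and the statement about chambers. If $H$ is reductive, the triple is terminal, and the last assertion is condition (P) of Theorem \ref{terminal}.
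\end{proof}

\section{The Pair $(SU(n,1),U(1)\ltimes N)$}

We check the criterion for a nonreductive subgroup. Let $G=SU(n,1)$ with $n\ge2$, so that $N$ is a Heisenberg group. Let $U(1)$ be the identity component of the center of $Z_K(A)$. It acts on $\fr n/[\fr n,\fr n]\cong\mathbb C^{n-1}$ by nontrivial scalars.

\begin{proposition}
Every discrete series representation of $SU(n,1)$ has finite multiplicities when restricted to $H=U(1)\ltimes N$.
\end{proposition}

\begin{proof}
Use coordinates $(t,x,z)\in\RR\times\mathbb C^{n-1}\times\RR$ on $\fr h^*$, with $z$ dual to the center of $\fr n$. After a normalization, $z$ and $q=t+|x|^2/z$ are $H$ invariant on the set $z\neq0$. The function $q$ is also $A$ invariant.

On the compact set $K\lambda$, the coordinate $t$ is bounded. Also $(x,z)\ne0$ there, because a regular elliptic element lies in no proper parabolic subalgebra. Fixing $q$ gives $|x|^2\le C|z|$ on $K\lambda$, which keeps $|z|$ away from zero. Write a point of $\cO$ as $uak\lambda$ with $u\in N$, $a\in A$, $k\in K$. Fixing both $q$ and $z\ne0$ then confines $a$ to a compact set. The $H$ orbits with $z\ne0$ are closed, so their reduced spaces are compact. Theorem \ref{main} applies.
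\end{proof}

In this example the spectrum is purely continuous, since the center of $N$ has no eigenvectors. The generic reduced spaces have dimension $n^2-n-2$, which is positive for $n\ge3$.

\end{document}
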